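\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Hm}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{The exact Hausdorff measure of the CLE gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $8/3<\kappa<8$, the points left unsurrounded by the conformal loop ensemble $\CLE_\kappa$ form a random fractal, called the carpet or gasket, of Hausdorff dimension $d=2-(8-\kappa)(3\kappa-8)/(32\kappa)$. We prove for every such $\kappa$ that its exact Hausdorff gauge is $r^d(\log\log(1/r))^{1-d/2}$. The Hausdorff measure in this gauge is a deterministic multiple of the conformally covariant measure of Miller--Schoug, which Miller--Yuan identified with the Minkowski content. We also prove that this measure obeys a law of the iterated logarithm, and that its upper tail is $\exp(-x^{2/(2-d)})$ up to constants in the exponent.
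\end{abstract}
\maketitle

\section{Introduction}

Conformal loop ensembles are random families of noncrossing loops in a proper simply connected domain $D\subset\mathbb C$, whose laws are preserved by conformal maps \cite{She,ShW}. They are the proved or conjectured scaling limits of the cluster boundaries of critical planar lattice models. The loops of $\CLE_\kappa$ are simple and disjoint when $8/3<\kappa\le4$, and can then be built from a Brownian loop soup. When $4<\kappa<8$ they touch themselves and one another, and are built from a tree of $\SLE_\kappa(\kappa-6)$ curves.

Let $\Gamma$ be a $\CLE_\kappa$ in $D$, and let $\G$ consist of the points of $\overline D$ which no loop surrounds. We call $\G$ the \emph{gasket} for all $\kappa$, although \emph{carpet} is customary for $\kappa\le4$. Put
\begin{equation}\label{eh}
\alpha=\frac{(8-\kappa)(3\kappa-8)}{32\kappa},\qquad d=2-\alpha,\qquad
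h(r)=r^d\Big(\log\log\frac1r\Big)^{\alpha/2}\quad\text{for small }r,
\end{equation}
and let $\Hm^h$ be the Hausdorff measure with gauge $h$. Let $\mu$ be the conformally covariant measure on $\G\cap D$ constructed by Miller and Schoug \cite{MSch}, in any fixed normalization. Our main theorem identifies it as a Hausdorff measure.

\begin{theorem}\label{tmain}
For each $\kappa\in(8/3,8)$ there are constants $K,K'\in(0,\infty)$ such that, for a $\CLE_\kappa$ in any proper simply connected domain $D$, almost surely
\begin{equation}\label{emain}
\Hm^h(\G\cap A)=K\mu(A)\qquad\text{for all Borel sets }A\subseteq D,
\end{equation}
and
\begin{equation}\label{elil}
\limsup_{r\downarrow0}\frac{\mu(B(z,r))}{h(r)}=K'\qquad\text{for $\mu$-almost every }z.
\end{equation}
If $D$ is the unit disk $\D$, then $0<\Hm^h(\G)<\infty$ almost surely.
\end{theorem}

For example, the gauge for the percolation gasket ($\kappa=6$) is $r^{91/48}(\log\log(1/r))^{5/96}$. Since $r^d/h(r)\to0$, the theorem also shows that the $d$-dimensional Hausdorff measure of $\G\cap D$ is zero. We do not compute $K$ or $K'$. The power of the iterated logarithm comes from the following tail estimate.

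\begin{theorem}\label{ttail}
For each $\kappa\in(8/3,8)$ there are $c,C\in(0,\infty)$ such that, for a $\CLE_\kappa$ in $\D$,
\[
\exp(-Cx^{2/\alpha})\le\PP[\mu(\D)\ge x]\le C\exp(-cx^{2/\alpha})\qquad\text{for all }x\ge1.
\]
\end{theorem}

That $\G$ has dimension at most $d$ is due to Schramm, Sheffield and Wilson \cite{SSW}. Equality was proved by Nacu and Werner \cite{NW} for $\kappa\le4$ and by Miller, Sun and Wilson \cite{MSW} for $\kappa>4$. Miller and Yuan \cite{MY} recently showed that $\mu$ is a multiple of the Minkowski content of $\G$. They also showed that the mass of a compact set has all moments, and that disks of radius $r$ centered on $\G$ have mass $r^{d+o(1)}$, locally uniformly. To our knowledge these were the sharpest results on the size of the gasket. They determine the gauge only up to a factor $r^{o(1)}$.

Gauges of the form (\ref{eh}) were found for random recursive constructions by Graf, Mauldin and Williams \cite{GMW}. For the chordal $\SLE$ curve the analogous gauge was obtained recently in \cite{OAI}. Zhan identified the resulting measure with natural length \cite{Zh1} and proved sharp exponential integrability of that length \cite{Zh2}. Tail bounds analogous to Theorem~\ref{ttail} are known for the largest cluster of critical lattice percolation \cite{Kiss} and for the Ising magnetization field \cite{CGN}.

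We follow the classical scheme for exact gauges, which combines a density theorem with a covering of the exceptional points \cite{RT,TW}. The main obstacle is an $n$-point estimate with a constant growing only exponentially in $n$, since for $\kappa>4$ there is no loop soup to make disjoint disks independent. We explore toward one marked point at a time. We show that a branch which has gone deep into a disk around its target rarely leaves that disk, however complicated the remaining domain is. This pays for every change of target. For the matching lower tail bound, we use the maximum principle to cut off $N$ domains of size at least $cN^{-1/2}$, at a bounded cost for each.

\subsection*{Outline}
Section~\ref{sprelim} states the known results that we use. Section~\ref{sproofs} contains the proofs of Theorems~\ref{tmain} and~\ref{ttail}.

\section{Preliminaries}\label{sprelim}

Positive constants $c,C$ may change from line to line, and depend only on $\kappa$ unless a subscript indicates otherwise. We write $\CR(z,D)$ for the conformal radius of $D$ seen from $z$. Note that $0<\alpha<1/3$ and $\alpha<1-\kappa/8$.

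\subsection{The gasket and its measure}

We keep only the outermost loops of $\Gamma$. A loop \emph{surrounds} the points about which it has nonzero winding number. In $\D$, almost surely only finitely many loops exceed any given positive diameter \cite{ShW,IG4}, and a given boundary point lies on no loop.

For $z\in D$ let $O_z$ be the component of $D\setminus\G$ containing $z$, and let
\[
T^z=\log\frac{\CR(z,D)}{\CR(z,O_z)}.
\]
Its law depends on neither $z$ nor $D$, and we write $T=T^0$ when $D=\D$. By \cite{SSW} (see also \cite[Proposition~2.4]{MSW}),
\begin{equation}\label{essw}
ce^{-\alpha t}\le\PP[T\ge t]\le Ce^{-\alpha t}\qquad(t\ge0).
\end{equation}
The upper bound trivially extends to $t<0$. With Koebe's theorem it gives
\begin{equation}\label{eone}
\PP[\dist(z,\G)\le\eps]\le C\big(\eps/\dist(z,\partial D)\big)^\alpha\qquad(\eps>0).
\end{equation}

\begin{lemma}\label{ltilt}
Let $S\ge0$ be a random variable and $\A$ an event such that, given $\A$ and $S$, the variable $T-S$ has the law of $T$. Then $\E[e^{\alpha S};\A]\le1$.
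\end{lemma}

\begin{proof}
For $0<\lambda<\alpha$ we have $\E[e^{\lambda S};\A]\,\E e^{\lambda T}\le\E e^{\lambda T}<\infty$. Divide and let $\lambda\uparrow\alpha$.
\end{proof}

Let $U\subseteq D$ be open and simply connected. Take the loops which meet $D\setminus U$, together with the points they surround, and remove the closure of their union from $U$. Call the result $U^\Gamma$. For a component $V$ of $U^\Gamma$, let $\Gamma_V$ be the loops lying in $V$, which may touch $\partial V$. They surround only points of $V$, and their gasket agrees with $\G$ in $V$.

\begin{proposition}[{\cite[Definition~1.1 and Theorem~1.2]{MSch}}]\label{pms}
One can assign to the $\CLE_\kappa$ in each domain $D$ a measure $\mu=\mu_\Gamma$ on $\G\cap D$, determined by $\Gamma$, such that $\mu(D)>0$ almost surely and the following hold.
\begin{enumerate}
\item[(i)] For conformal $\varphi$ on $D$ and Borel $A\subseteq D$, we have $\mu_{\varphi(\Gamma)}(\varphi(A))=\int_A|\varphi'|^d\,d\mu_\Gamma$.
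\item[(ii)] If $V$ is the component of $U^\Gamma$ containing a given point, then conditionally on $\Gamma\setminus\Gamma_V$ and $\mu|_{D\setminus V}$, the pair $(\Gamma_V,\mu|_V)$ is a $\CLE_\kappa$ in $V$ with its measure.
\item[(iii)] Compact subsets of $D$ have finite expected mass.
\end{enumerate}
Every assignment of a measure on $\G\cap D$ which is determined by $\Gamma$ and satisfies \textup{(i)--(iii)} is a deterministic multiple of $\mu$.
\end{proposition}

\begin{proposition}[{\cite[Theorem~1.2]{MY}}]\label{pmy}
Give mass $2^{-dk}$ to each dyadic square of side $2^{-k}$ which is compactly contained in $D$ and meets $\G$. As $k\to\infty$, these measures almost surely converge vaguely in $D$ to a positive deterministic multiple of $\mu$.
\end{proposition}

\subsection{Brownian loop soups}

For $8/3<\kappa\le4$, the loops of $\Gamma$ are the outer boundaries of the outermost clusters of a Brownian loop soup of some intensity $\beta\in(0,1/2]$ \cite{ShW}. Take $D=\D$. Jego, Lupu and Qian \cite[Theorem~1.2]{JLQ} proved that
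\begin{equation}\label{ejlq}
\PP\big[\text{a cluster meets both }\partial B(0,r)\text{ and }\partial B(0,e^{-1})\big]=|\log r|^{-1+\beta+o(1)}\qquad(r\downarrow0).
\end{equation}
For a family $F$ of Brownian loops, let $\Ext F$ be the unbounded component of the complement of the closure of their union. Van de Brug, Camia and Lis \cite[Theorem~4.1]{BCL} proved that almost surely every cluster $F$ has finite subclusters $F_N$ with $\Ext F_N\to\Ext F$ in Hausdorff distance.

\begin{lemma}\label{lsoup}
For an open disk $B\subseteq\D$, the event $\{\G\cap\overline B\ne\varnothing\}$ agrees almost surely with a decreasing event which depends only on the Brownian loops not contained in $B$.
\end{lemma}

\begin{proof}
The event fails exactly when $\overline B$ lies strictly inside the outer boundary of a cluster. By the approximation just quoted, this holds exactly when $\overline B\cap\overline{\Ext F}=\varnothing$ for some finite family $F$ of loops of the soup. For such $F$, the loops contained in $B$ do not meet $\partial\Ext F$. Deleting them therefore leaves $\Ext F$ unchanged.
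\end{proof}

\subsection{The exploration tree}

Let $4<\kappa<8$. We recall the construction of \cite{She}; see also \cite[Section~2]{MSW}. A \emph{marked domain} $(D,w,o)$ is a bounded simply connected domain with locally connected boundary, together with two prime ends: the tip $w$ and the force point $o$. We allow $o$ to lie immediately next to $w$.

For $z\in D$ let $\eta^z$ be the radial $\SLE_\kappa(\kappa-6)$ from $(w,o)$ to $z$, which is a continuous curve \cite{IG1}. Let $D^z_t$ be the component of $D\setminus\eta^z[0,t]$ containing $z$, with time chosen so that $\CR(z,D^z_t)=e^{-t}\CR(z,D)$. Let $\theta^z_t/2\pi$ be the harmonic measure in $D^z_t$, seen from $z$, of the counterclockwise arc from the force point to the tip. Then $\theta^z$ solves
\[
d\theta_t=\sqrt\kappa\,dB_t+\frac{\kappa-4}2\cot(\theta_t/2)\,dt,
\]
with instantaneous reflection at $0$ and $2\pi$, both of which are accessible. We say that $z$ \emph{dies} at the first time $\sigma^z$ at which $\theta^z=2\pi$. We use the following facts.

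\begin{enumerate}
\item[(E1)] \emph{Target invariance} \cite{SchW,She}. Radial or chordal $\SLE_\kappa(\kappa-6)$ curves from $(w,o)$ with different targets agree, up to time change, until they separate the targets. For the target $o$ the curve is an ordinary chordal $\SLE_\kappa$.
\item[(E2)] \emph{Markov property.} In the tree, branches coincide until their targets are separated and are independent afterwards. Suppose that pieces of branches are revealed successively, each up to a stopping time. Every target then has a current marked domain, and two such domains are equal or disjoint. Given what has been revealed, each branch continues as a radial $\SLE_\kappa(\kappa-6)$ in its current marked domain.
\item[(E3)] \emph{Loops.} The tree in $\D$ started with $\theta_0=0$ generates $\Gamma$, with $O_z=D^z_{\sigma^z}$ and $T^z=\sigma^z$. If $\theta^z$ returns to $0$ at a stopping time $\tau<\sigma^z$, then every loop which meets $D^z_\tau$ or surrounds one of its points lies in $\overline{D^z_\tau}$.
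\item[(E4)] \emph{Clockwise loops} \cite[Proposition~3.3]{MSW}. In that tree, with positive probability $\eta^0$ closes a clockwise loop around $0$ inside $\frac14\D$ before time $\sigma^0$.
\end{enumerate}

The diffusion started at $0$ passes through every other starting point before reaching $2\pi$. Hence (\ref{essw}) gives, in every marked domain,
\begin{equation}\label{eonetree}
\PP\big[\dist(z,\eta^z[0,\sigma^z])\le\eps\big]\le C_1\big(\eps/\dist(z,\partial D)\big)^\alpha .
\end{equation}
Until $\theta^z$ hits $\{0,2\pi\}$, the branch is a chordal $\SLE_\kappa$. So the one-point estimate for chordal $\SLE_\kappa$ \cite[Proposition~4]{Bef} gives, uniformly in $\theta_0$,
\begin{equation}\label{eexc}
\PP\big[0<\theta_u<2\pi\text{ for all }u\le t\big]\le Ce^{-(1-\kappa/8)t}.
\end{equation}

\subsection{Distortion and density estimates}

We use the following facts about a conformal map $\varphi\colon\D\to D$; see \cite[Theorems~1.3 and~4.20]{Pom}. Koebe's theorems give $\dist(z,\partial D)\le\CR(z,D)\le4\dist(z,\partial D)$ and, for $|\zeta|\le b<1$,
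\begin{equation}\label{ekoebe}
|\varphi'(\zeta)|\ge c_b|\varphi'(0)|,\qquad|\varphi(\zeta)-\varphi(0)|<(1-b)^{-2}|\varphi'(0)|.
\end{equation}
By the Gehring--Hayman theorem, the length of $\varphi([0,1))$ is at most an absolute constant times the length of the image of any other curve in $\D$ from $0$ to $1$.

If a chordal Loewner hull in the upper half-plane $\HH$ lies in $\overline B(0,R)$, then its Loewner map $g$ moves points by at most $3R$ \cite[Corollary~3.44]{Law}. The driving value $W$ therefore satisfies $|W|\le4R$, and
\begin{equation}\label{emove}
|g(\zeta)-W-\zeta|\le7R.
\end{equation}

Finally, for a finite Borel measure $\nu$ in the plane let $\Theta_\nu(z)=\limsup_{r\downarrow0}\nu(B(z,r))/h(r)$. The density theorem of Rogers and Taylor \cite{RT} states that, for Borel $A$ and $\lambda>0$,
\begin{equation}\label{ert}
\Theta_\nu\le\lambda\text{ on }A\ \Rightarrow\ \nu(A)\le C\lambda\Hm^h(A),\qquad
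\Theta_\nu\ge\lambda\text{ on }A\ \Rightarrow\ \lambda\Hm^h(A)\le C\nu(A).
\end{equation}

\section{Proofs}\label{sproofs}

Unless stated otherwise, $\Gamma$ is a $\CLE_\kappa$ in $\D$. In Section~\ref{ssmulti} we prove the multi-point estimate and deduce moment bounds for $\mu$, assuming an escape estimate which is proved in Section~\ref{ssescape}. Section~\ref{sslower} gives the lower bound in Theorem~\ref{ttail}. Section~\ref{ssheavy} uses that bound to find a disk of unusually large mass around all but very few points near the gasket. Theorem~\ref{tmain} follows in Section~\ref{sshaus}.

\subsection{The multi-point estimate}\label{ssmulti}

\begin{proposition}\label{pmulti}
Let $B=B(z,r)\subseteq\D$ and $n\ge1$. Let $B_i=B(z_i,r_i)$, $1\le i\le n$, be disks whose closures are disjoint and contained in $B$. Then for all $\eps>0$,
\[
\PP\big[\G\cap\overline B\ne\varnothing,\ \dist(z_i,\G)\le\eps\text{ for all }i\big]
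\le C^n\Big(\frac r{1-|z|}\Big)^\alpha\prod_{i=1}^n\Big(\frac\eps{r_i}\Big)^\alpha .
\]
\end{proposition}

For $\kappa>4$ we record the visits of the exploration to concentric circles, as Rezaei and Zhan \cite{RZ} do for $\SLE$. The following lemma is what keeps the constant exponential in $n$.

\begin{lemma}\label{lescape}
Let $4<\kappa<8$. There are $\gamma,C_2>0$ with the following property. Let $(D,w,o)$ be a marked domain, $z\in D$ and $\rho=\dist(z,\partial D)$. Suppose that $w$ is the prime end reached by a straight segment of length $\rho$ from $z$. Then
\[
\PP[\eta^z\not\subset B(z,R\rho)]\le C_2R^{-\gamma}\qquad\text{for all }R\ge1.
\]
\end{lemma}

The hypothesis holds at the first time that a branch hits a closed disk which is centered at its target and contained in its domain. Indeed, the tip is then a point not visited before. The old boundary and the earlier part of the curve form a connected set avoiding this point, so it corresponds to a single prime end.

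\begin{proof}[Proof of Proposition~\ref{pmulti}]
Suppose first that $\kappa\le4$. We may discard the indices with $\eps\ge r_i$. The Brownian loops contained in $B_i$ define a $\CLE_\kappa$ in $B_i$, whose gasket $\G_i$ contains $\G\cap B_i$. The sets $\G_i$ are independent, and by Lemma~\ref{lsoup} they are jointly independent of $\{\G\cap\overline B\ne\varnothing\}$. Now apply (\ref{eone}) to $\G$ and to each $\G_i$.

For the rest of the proof let $\kappa>4$. Put $M=2C_1e^\alpha$ and fix an integer $s\ge1$ with
\begin{equation}\label{es}
MC_2\sum_{l>s}e^{-\gamma l}\le1.
\end{equation}
Let $m_i=\lfloor\log(r_i/\eps)\rfloor$. We may discard the indices with $m_i\le s$, because for them $\eps/r_i\ge e^{-s-1}$. Let $S_{i,k}$ be the circle $\partial B(z_i,r_ie^{-k})$. By (E3), the event in the proposition implies the event $E$ that each $\eta^{z_i}$ hits $S_{i,m_i}$ by time $\sigma^{z_i}$.

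\emph{Step 1: Reaching $B$.} If $r<1-|z|$, run $\eta^z$ until it hits $\overline B$. On $\{\G\cap\overline B\ne\varnothing\}$ this happens by time $\sigma^z$, and the latter event has probability at most $C_1(r/(1-|z|))^\alpha$. All the $z_i$ then share a marked domain containing $B$. If $r=1-|z|$, this is true from the start. It remains to bound the conditional probability of $E$ by $\prod_iC(\eps/r_i)^\alpha$.

\emph{Step 2: Weights.} At any later stage, let the \emph{level} $k_i$ be the largest $k\in\{s+1,\dots,m_i\}$ such that the revealed part of $\eta^{z_i}[0,\sigma^{z_i}]$ meets $S_{i,k}$. Set $k_i=s$ if there is none. Give the index $i$ the weight
\[
\omega_i=\begin{cases}
1&\text{if }k_i=m_i,\\
0&\text{if $k_i<m_i$ and $z_i$ has died},\\
Me^{-\alpha(m_i-k_i)}&\text{otherwise.}
\end{cases}
\]
In the last case call $i$ \emph{pending}. We explore in rounds, and stop as soon as some weight is zero or no index is pending.

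\emph{Step 3: One round.} Take the least pending index $i$. Run $\eta^{z_i}$ until it first hits $S_{j,k_j+1}$ for some pending $j$, possibly $j=i$. This takes finite time, and no level changes before then. Until that moment the closed disk bounded by $S_{j,k_j+1}$ lies in the current domain of $z_j$, while the curve stays in the closure of the current domain of $z_i$. By (E2) these two domains coincide, so the curve is also the branch of $z_j$.

Write $k=k_j+1$ for the level just reached, and $m=m_j$. Now run $\eta^{z_j}$ until $z_j$ dies or the curve hits $S_{j,m}\cup\partial B_j$. This piece lies in $\overline{B_j}$, so no weight other than $\omega_j$ can increase during the round.

Condition on the exploration up to the hit of $S_{j,k}$. By (\ref{eonetree}), the probability of reaching level $l\ge k$ is at most $C_1e^{-\alpha(l-k)}$. For the round to end with $j$ pending at level $l$, the curve must then return from $S_{j,l}$ to $\partial B_j$. By Lemma~\ref{lescape} this has conditional probability at most $C_2e^{-\gamma l}$. By (\ref{es}), the expected final value of $\omega_j$ is therefore at most
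\[
C_1e^{-\alpha(m-k)}+\sum_{l=k}^{m-1}C_1e^{-\alpha(l-k)}\,C_2e^{-\gamma l}\,Me^{-\alpha(m-l)}
\le2C_1e^{-\alpha(m-k)}=Me^{-\alpha(m-k+1)}.
\]
The right side is the value of $\omega_j$ before the round.

Thus $\prod_i\omega_i$ is a supermartingale along the rounds. Every completed round raises a level, so there are at most $\sum_im_i$ rounds. On $E$ the final product equals $1$. Hence the conditional probability of $E$ is at most
\[
\prod_iMe^{-\alpha(m_i-s)}\le\prod_iMe^{\alpha(s+1)}(\eps/r_i)^\alpha.\qedhere
\]
\end{proof}

\begin{proposition}\label{pmom}
For $B=B(z,r)\subseteq\D$, integers $n\ge1$ and $x\ge1$, the variable $X=r^{-d}\mu(B)$ satisfies
\begin{align}
\E[X^n]&\le C^nn^{n\alpha/2}\Big(\frac r{1-|z|}\Big)^\alpha,\label{emom}\\
\E[X;\,X\ge x]&\le C\exp(-cx^{2/\alpha})\Big(\frac r{1-|z|}\Big)^\alpha.\label{eupper}
\end{align}
\end{proposition}

\begin{proof}
By Proposition~\ref{pmy}, with $\eps\downarrow0$ along powers of two,
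\[
\mu(B)\le C\,\mathbf 1\{\G\cap\overline B\ne\varnothing\}\liminf\eps^{-\alpha}\operatorname{area}\{y\in B:\dist(y,\G)\le\eps\}.
\]
For $z_1,\dots,z_n\in B$, let $\ell_i$ be the distance from $z_i$ to $\partial B\cup\{z_j:j\ne i\}$. Apply Fatou's lemma and Proposition~\ref{pmulti} with $r_i=\ell_i/3$. After rescaling $B$ to $\D$, the bound (\ref{emom}) reduces to
\begin{equation}\label{eint}
\int_{\D^n}\prod_i\ell_i^{-\alpha}\,dz_1\cdots dz_n\le C^nn^{n\alpha/2}.
\end{equation}
Such nearest-neighbor integrals are familiar from the Coulomb gas and imaginary chaos \cite{GP,JSW}; here is a short proof. Put $u(t)=\max\{1,(t\sqrt n)^{-\alpha}\}$. Let $\ell_i^-$ and $\ell_i^+$ be the distances from $z_i$ to the points of smaller and of larger index, taken to be infinite if there are none. Then
\[
\ell_i^{-\alpha}\le n^{\alpha/2}\,u(\ell_i^-)\,u(\ell_i^+)\,u(1-|z_i|).
\]
For fixed $z_1,\dots,z_{i-1}$,
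\[
\int_\D u(\ell_i^-)^3\,dz_i\le\pi+n\int_{|y|<n^{-1/2}}(|y|\sqrt n)^{-3\alpha}\,dy\le C.
\]
Integrating successively gives $\int\prod_iu(\ell_i^-)^3\le C^n$, and the same holds for $\ell_i^+$. Also $\int_\D u(1-|y|)^3\,dy\le C$, since $3\alpha<1$. H\"older's inequality now gives (\ref{eint}).

For (\ref{eupper}), use $\E[X;X\ge x]\le x^{1-n}\E[X^n]$ with $n=\max\{1,\lfloor(x/eC)^{2/\alpha}\rfloor\}$, where $C$ is the constant in (\ref{emom}).
\end{proof}

\subsection{Probability of an escape}\label{ssescape}

Throughout this subsection $4<\kappa<8$. We deduce Lemma~\ref{lescape} from a boundary estimate which is uniform in the force point. The idea of combining such an estimate with an area bound, in order to control $\SLE$ in a rough domain, appears in the work of Garban, Rohde and Schramm \cite{GRS}.

\begin{lemma}\label{lbdy}
There is $\gamma_0>0$ such that a radial $\SLE_\kappa(\kappa-6)$ curve $\eta$ in $\D$ from $1$ to $0$, with any force point, satisfies
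\[
\PP\big[\dist(y,\eta)\le\eps|y-1|\big]\le C\eps^{\gamma_0}\qquad\text{for all }y\in\partial\D\setminus\{1\},\ \eps>0.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lescape}]
We may take $z=0$ and $\rho=1$. Let $\varphi\colon\D\to D$ be conformal with $\varphi(0)=0$ and $\varphi(1)=w$. It extends continuously to $\overline\D$, and $\eta^z=\varphi(\eta)$ with $\eta$ as in Lemma~\ref{lbdy}. As $|w|=1$, it suffices to bound, for large $R$, the probability that $|\varphi(\zeta)-w|\ge R$ for some $\zeta\in\eta$.

Let $f=\log(\varphi-w)$. Koebe's theorem gives
\begin{equation}\label{ebloch}
|f'(\xi)|\le\frac4{1-|\xi|}.
\end{equation}
Write $\xi^*=\xi/|\xi|$. For $k\ge2$, let $Q_k$ be the random set of $\xi\in\D\setminus\{0\}$ such that
\[
e^{-4}\le|\varphi(\xi)-w|\le e^4R,\qquad1-|\xi|\le2^{1-k}|\xi^*-1|,\qquad\dist(\xi^*,\eta)\le8(1-|\xi|),
\]
and let $X_k=\int_{Q_k}|f'|^2$. By a change of variables, the integral of $|f'|^2$ over the region defined by the first condition is at most $2\pi(\log R+8)$. Lemma~\ref{lbdy} and Fubini's theorem therefore give
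\begin{equation}\label{exk}
\E X_k\le C2^{-\gamma_0k}\log R.
\end{equation}

Suppose that $\zeta=|\zeta|e^{i\vartheta}\in\eta$, with $|\vartheta|\le\pi$, satisfies $|\varphi(\zeta)-w|\ge R$. Put $p_v=(1-v)e^{i\vartheta}$ and $v_0=|\vartheta|/\pi$. By the hypothesis on $w$ and the Gehring--Hayman theorem, $|\varphi-w|$ is bounded on $[0,1]$ by an absolute constant. For $v\ge v_0$, the point $p_v$ is joined to $1-v$ by a circular arc of length at most $\pi v$. So (\ref{ebloch}) gives $|\varphi(p_v)-w|\le C_0$ for such $v$, with an absolute constant $C_0\ge1$. For $R>C_0$ it follows that $1-|\zeta|<v_0$ and
\begin{equation}\label{eradial}
\log\frac R{C_0}\le\int_I|f'(p_v)|\,dv,\qquad I=\{v\in(1-|\zeta|,v_0]:1\le|\varphi(p_v)-w|\le R\}.
\end{equation}

Let $v\in I$ with $v\le2^{-k}v_0$ and $k\ge2$. We claim that $B(p_v,v/2)\subseteq Q_k$. A point $\xi$ of this disk has $v/2\le1-|\xi|\le3v/2$ and $|\xi^*-e^{i\vartheta}|\le3v$. The three conditions defining $Q_k$ then follow in turn from
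\[
|f(\xi)-f(p_v)|\le4,\qquad|\xi^*-1|\ge2v_0-3v\ge2^kv,\qquad|\xi^*-\zeta|\le4v.
\]
By the claim and the mean value inequality, $v^2|f'(p_v)|^2\le4X_k/\pi$.

The interval $[2^{-k-1}v_0,2^{-k}v_0]$ thus contributes at most $\sqrt{X_k}$ to (\ref{eradial}) when $k\ge2$. By (\ref{ebloch}), it also contributes at most $4\log2<3$ for every $k\ge0$. With $k_0=\lfloor\frac16\log R\rfloor$ we obtain, for large $R$,
\[
\sum_{k\ge k_0}\sqrt{X_k}\ge\tfrac12\log R-\log C_0\ge1.
\]
By (\ref{exk}) and Markov's inequality, this has probability at most $C2^{-\gamma_0k_0/2}\sqrt{\log R}$, which is bounded by a negative power of $R$ for large $R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lbdy}]
Consider a chordal $\SLE_\kappa(\kappa-6)$ in $\HH$ from $0$ to $\infty$ with force point $x$, where $x$ is nonzero real or one of $0^+,0^-,\infty$. Let $N(r)$ be the largest modulus reached by the curve up to the first time its hull contains $\HH\cap B(0,r)$. We first show that $N(r)/r$ is tight, uniformly in $r$ and $x$.

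If $x\in\{0^\pm,\infty\}$, the law of $N(r)/r$ does not depend on $r$. The curve is transient \cite[Theorem~1.3]{IG1}. It hits both half-lines at arbitrarily large times, since it is scale invariant and both $0$ and $\kappa-6$ are below the hitting threshold $\kappa/2-2$. So it eventually joins the two half-lines outside $B(0,r)$, and $N(r)<\infty$.

By scaling and reflection, the only remaining case is $x=1$. By (E1), the curve is initially the image of an ordinary chordal $\SLE_\kappa$ under $\zeta\mapsto\zeta/(1+\zeta)$, at least while the latter curve stays in $\overline B(0,1/2)$. Denote its radii by $\widetilde N$. On $\{\widetilde N(2r)\le1/2\}$ we have $N(r)\le2\widetilde N(2r)$, which gives tightness as $r\downarrow0$.

Next, the driving function hits the force point at a finite time, because their difference is a multiple of a Bessel process of dimension $3-8/\kappa<2$. Let $\varrho$ be the radius of the hull at that time. By (\ref{emove}),
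\[
N(r)\le7\varrho+N'(r+7\varrho),
\]
where $N'$ refers to an independent curve with force point $0^+$. This gives tightness on $r\ge r_0$ for each $r_0>0$.

We can therefore fix $L$ with $\PP[N(r)\ge Lr]\le1/2$ for all $r$ and $x$. Apply the Markov property and (\ref{emove}) at the exit time of $B(0,R)$, for $R\ge2$. With conditional probability at least $1/2$, the hull contains $\HH\cap B(0,2)$ before the curve exits $B(0,(8L+7)R)$. Iterating gives $\PP[N(2)\ge R]\le CR^{-\gamma_0}$ for some $\gamma_0>0$, uniformly in $x$.

Finally, let $\psi\colon\D\to\HH$ be the M\"obius map with $|\psi(\zeta)|=|\zeta-1|/|\zeta-y|$. By (E1), $\psi(\eta)$ agrees with one of the chordal curves above until $\psi(0)$ is swallowed, and afterwards it stays in the closure of the hull. Since $|\psi(0)|=1$, the whole curve $\psi(\eta)$ lies in $\overline B(0,N(2))$. For $\eps\le1/2$, the inequality $|\zeta-y|\le\eps|y-1|$ implies $|\psi(\zeta)|\ge1/(2\eps)$. The lemma follows.
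\end{proof}

\subsection{Probability of a large mass}\label{sslower}

We return to general $\kappa\in(8/3,8)$.

\begin{proposition}\label{plower}
For a $\CLE_\kappa$ in any proper simply connected domain $D$, any $z\in D$ and any $x\ge1$,
\[
\PP\big[\mu(D)\ge x\CR(z,D)^d\big]\ge\exp(-Cx^{2/\alpha}).
\]
\end{proposition}

The proof repeatedly applies the following way of cutting a domain in two.

\begin{lemma}\label{lsplit}
For each $p<1$ there are $a\in(0,1/2)$ and a simply connected open set $U_*\subset\HH$ such that, for a $\CLE_\kappa$ in $\HH$, the following event $\mathcal S$ has probability greater than $p$. The set $U_*^\Gamma$ has components $V^0$ and $V^\infty$ with
\[
\HH\cap B(0,2a)\subseteq V^0\subseteq B(0,1),\qquad\HH\setminus\overline B(0,1/a)\subseteq V^\infty.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{plower}]
We have $\PP[\mu(\frac12\D)>0]>0$ for the ensemble in $\D$, since countably many M\"obius images of $\frac12\D$ cover $\D$. By covariance and (\ref{ekoebe}), there is thus $c_1>0$ such that the ensemble in any domain $W$ satisfies
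\begin{equation}\label{eseed}
\PP\big[\mu(W)\ge c_1\CR(y,W)^d\big]\ge c_1\qquad\text{for all }y\in W.
\end{equation}

Assume that $\CR(z,D)=1$, and apply Lemma~\ref{lsplit} with $p=1/2$. Fix an integer $N\ge1$ and put $L=2\sqrt N/a$. Starting from $D_0=D$, we perform $N$ steps.

Given $D_k\ni z$, we choose a conformal map $\psi\colon\HH\to D_k$ with
\begin{equation}\label{echoice}
\psi(iL)=z,\qquad\CR(\psi(ia),D_k)\ge\frac aL\CR(z,D_k).
\end{equation}
To see that one exists, let $\varphi\colon\D\to D_k$ be conformal with $\varphi(0)=z$. As $\psi$ ranges over the maps with $\psi(iL)=z$, the point $\zeta=\varphi^{-1}(\psi(ia))$ ranges over the circle of radius $(L-a)/(L+a)$. By the maximum principle, $|\varphi'(\zeta)|\ge|\varphi'(0)|$ somewhere on this circle; take the point of least argument with this property. Since $\CR(\varphi(\zeta),D_k)=(1-|\zeta|^2)|\varphi'(\zeta)|$ and $1-|\zeta|^2\ge a/L$, this gives (\ref{echoice}).

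Call the step successful if $\mathcal S$ occurs for the ensemble in $D_k$ pulled back by $\psi$, and if moreover $W_k=\psi(V^0)$ satisfies $\mu(W_k)\ge c_1\CR(\psi(ia),W_k)^d$. In that case put $D_{k+1}=\psi(V^\infty)$. By Proposition~\ref{pms}(ii) and (\ref{eseed}), a step succeeds with conditional probability at least $c_1/2$. Given its outcome, the loops in $D_{k+1}$ again form a $\CLE_\kappa$.

Suppose that all $N$ steps succeed. Using the map $\zeta\mapsto\zeta+1/(a^2\zeta)$ from $\HH\setminus\overline B(0,1/a)$ onto $\HH$, we find
\[
\frac{\CR(z,D_{k+1})}{\CR(z,D_k)}=\frac{\CR(iL,V^\infty)}{\CR(iL,\HH)}\ge\frac{1-(aL)^{-2}}{1+(aL)^{-2}}\ge1-\frac1{2N}.
\]
Hence $\CR(z,D_k)\ge1/2$ for all $k\le N$. Also $\CR(ia,V^0)\ge a=\frac12\CR(ia,\HH)$, so (\ref{echoice}) gives $\CR(\psi(ia),W_k)\ge a^2/(8\sqrt N)$. The sets $W_k$ are disjoint, and therefore $\mu(D)\ge cN^{1-d/2}=cN^{\alpha/2}$. This has probability at least $(c_1/2)^N$. Take $N=\lceil(x/c)^{2/\alpha}\rceil$.
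\end{proof}

\begin{proof}[Proof of Lemma~\ref{lsplit}]
Let $J$ be the unit semicircle in $\HH$ with a short open arc around $i$ removed. Then $U_*=\HH\setminus J$ is simply connected. Almost surely a loop surrounds $i$. So if the arc is short enough, then with probability greater than $p$ a single loop surrounds its closure. This loop must meet $J$, which joins the arc to the boundary. On that event $U_*^\Gamma$ avoids the whole semicircle.

It remains to see that $U_*^\Gamma$ almost surely contains neighborhoods in $\HH$ of $0$ and $\infty$, for we can then take $a$ small. Map to $\D$, where these two boundary points are at distance at least some $\delta>0$ from $J$. The loops which meet $J$ and have diameter less than $\delta/2$ stay $\delta/2$ away from both points, as do the sets they surround. Only finitely many other loops meet $J$, and none of them passes through either point.
\end{proof}

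\begin{proof}[Proof of Theorem~\ref{ttail}]
Apply (\ref{eupper}) with $B=\D$, and Proposition~\ref{plower} with $D=\D$ and $z=0$.
\end{proof}

\subsection{Heavy disks}\label{ssheavy}

To bound $\Hm^h(\G)$ from above we must also control the points of $\G$ which are not typical for $\mu$. This is the purpose of the next estimate.

\begin{proposition}\label{pheavy}
There is $c_*>0$ such that, for every compact $F\subset\D$ and every small $\delta>0$, the following holds for all sufficiently small $\eps$ and all $z\in F$:
\[
\PP\big[\dist(z,\G)\le\eps,\ \mu(B(z,r))<c_*h(r)\text{ for all }r\in[\eps,\delta]\big]\le C_F\,\eps^\alpha\Big(\log\frac1\eps\Big)^{-1/15}.
\]
\end{proposition}

We use a renewal structure. Let $U=\frac12\D$ and $\A=\{0\in U^\Gamma\}$. Almost surely, $\A$ occurs exactly when the loop surrounding $0$ is contained in $U$. On $\A$, let $V$ be the component of $U^\Gamma$ containing $0$ and set $\Delta=-\log\CR(0,V)$, so that $\Delta\ge\log2$. On $\A^c$ set $\Delta=T$. In both cases $\Delta\le T$. Proposition~\ref{pms}(ii) and Lemma~\ref{ltilt} give
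\begin{equation}\label{etilt}
\E[e^{\alpha\Delta};\A]\le1.
\end{equation}
We need two properties of this step, which are proved at the end of the subsection.

\begin{lemma}\label{lgap}
For all $s\ge1$ and $t\in\mathbb R$, we have $\PP[\Delta\ge s,\ T\ge t]\le Cs^{-1/3}e^{-\alpha t}$.
\end{lemma}

\begin{lemma}\label{ltrial}
There is $b\in(1/2,1)$ such that $Y=\mu(b\D\setminus U)$ satisfies $\PP[\A,\ Y\ge x]\ge\exp(-Cx^{2/\alpha})$ for all $x\ge1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pheavy}]
Let $V_0=\D$. Given $V_{k-1}\ni z$, let $\varphi_k\colon\D\to V_{k-1}$ be conformal with $\varphi_k(0)=z$ and $\varphi_k'(0)>0$. Pull back the ensemble in $V_{k-1}$ by $\varphi_k$, and let $(\A_k,\Delta_k,Y_k)$ be its version of $(\A,\Delta,Y)$. If $\A_k$ occurs, put $V_k=\varphi_k(V)$. Otherwise stop; in that case $T^z=\Delta_1+\dots+\Delta_k$.

By Proposition~\ref{pms}(ii), on $\A_1\cap\dots\cap\A_k$ the next pulled-back ensemble is a $\CLE_\kappa$ independent of the first $k$ triples. Its value of $T$ is $T^z-\Delta_1-\dots-\Delta_k$.

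Set $t=\log(\CR(z,\D)/4\eps)$, so that $\dist(z,\G)\le\eps$ implies $T^z\ge t$. Take $\eps$ small, so that $t$ is large, and put
\[
m=\lfloor t^{1/10}\rfloor,\qquad s=t^{1/2},\qquad x=c_0(\log t)^{\alpha/2}.
\]
Here $c_0$ is chosen so that Lemma~\ref{ltrial} gives $\PP[\A,Y\ge x]\ge t^{-1/20}$. We exclude two events.

The first is that $T^z\ge t$ and some step $k\le m$ is performed with $\Delta_k\ge s$. Conditioning on the earlier steps and using Lemma~\ref{lgap} and (\ref{etilt}), we bound its probability by
\[
\sum_{k=1}^mCs^{-1/3}e^{-\alpha t}\,\E[e^{\alpha\Delta};\A]^{k-1}\le Ct^{-1/15}e^{-\alpha t}.
\]
The second is that $T^z\ge t$, that $\A_1,\dots,\A_m$ all occur, and that $Y_k<x$ for every $k\in(m/2,m]$. By (\ref{essw}) and (\ref{etilt}), its probability is at most
\[
Ce^{-\alpha t}\,\E[e^{\alpha\Delta};\A,Y<x]^{m/2}\le Ce^{-\alpha t}(1-t^{-1/20})^{m/2}\le Ct^{-1/15}e^{-\alpha t}.
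\]
Both bounds are of the size asserted in the proposition.

Suppose now that $T^z\ge t$ and that neither event occurs. Since $ms\le t^{3/5}<t$, the procedure cannot stop in its first $m$ steps. So $Y_k\ge x$ for some $k\in(m/2,m]$. The number $\rho=\varphi_k'(0)$ satisfies
\[
\CR(z,\D)\,e^{-t^{3/5}}\le\rho\le2^{1-m/2}.
\]
Put $r=(1-b)^{-2}\rho$. For small $\eps$, uniformly in $z\in F$, we have $r\in[\eps,\delta]$ and $\log\log(1/r)\le\log t$. By covariance and (\ref{ekoebe}),
\[
\mu(B(z,r))\ge\mu(\varphi_k(b\D))\ge c\rho^dx\ge c_*h(r),
\]
where $c_*$ depends only on $\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lgap}]
By (\ref{essw}) we may assume that $s$ is large. Since $\Delta\le T$, we may also assume that $t\ge s$.

Suppose that $\kappa\le4$. If $\Delta\ge s$, then some loop of $\Gamma$ not contained in $U$ meets $B(0,2e^{-s})$. On $\A^c$ this is the loop around $0$, and on $\A$ it exists because $\dist(0,\partial V)\le e^{-s}$. Hence a cluster of the soup meets both $\partial B(0,2e^{-s})$ and $\partial B(0,e^{-1})$. This is an increasing event, of probability at most $Cs^{-1/3}$ by (\ref{ejlq}). On the other hand, $T\ge t$ implies $\dist(0,\G)\le e^{-t}$. This is a decreasing event by Lemma~\ref{lsoup}, of probability at most $Ce^{-\alpha t}$. The Harris--FKG inequality for Poisson processes \cite[Theorem~20.4]{LP} bounds the probability of the intersection by the product.

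Suppose that $\kappa>4$. By (E4), there is a deterministic $L$ with $\PP[D^0_L\subseteq\frac14\D,\ \sigma^0>L]>0$. Let $S$ be the minimum of $\sigma^0$ and the first zero of $\theta^0$ after time $L$. We call $[0,S]$ a \emph{cycle}. It is \emph{fatal} if $S=\sigma^0$, \emph{good} if it is not fatal and $D^0_S\subseteq\frac14\D$, and \emph{neutral} otherwise.

A cycle is good with positive probability, since from any point of $[0,2\pi)$ the diffusion can hit $0$ before $2\pi$. Lemma~\ref{ltilt} gives $\E[e^{\alpha S};\text{not fatal}]\le1$, and so $\E[e^{\alpha S};\text{neutral}]<1$. By (\ref{eexc}) and $\alpha<1-\kappa/8$, we can choose $\lambda>\alpha$ with
\[
\E[e^{\lambda S}]<\infty,\qquad\E[e^{\lambda S};\text{neutral}]<1.
\]
After a neutral cycle, map the current domain to $\D$, fixing $0$, and run an independent cycle. Let $\tau$ be the time at which the first cycle that is not neutral ends. Summing a geometric series gives $\E e^{\lambda\tau}<\infty$.

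If the last cycle is fatal, then $\Delta\le T=\tau$. If it is good, then $D^0_\tau\subseteq\frac14\D$ by the Schwarz lemma, so (E3) gives $D^0_\tau\subseteq V$ and again $\Delta\le\tau$. In the good case, $T-\tau$ conditionally has the law of $T$. Therefore
\[
\PP[\Delta\ge s,\ T\ge t]\le C\,\E[e^{-\alpha(t-\tau)};\tau\ge s]\le Ce^{-(\lambda-\alpha)s}e^{-\alpha t}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ltrial}]
First, $\PP[\A]>0$. Otherwise $\Delta=T$ almost surely, and Lemma~\ref{lgap} with $s=t$ would contradict (\ref{essw}). Hence $\PP[\A,\ \CR(0,V)\ge c]>0$ for some $c>0$. Proposition~\ref{plower}, applied in $V$, then gives
\begin{equation}\label{einner}
\PP[\mu(U)\ge x]\ge\exp(-Cx^{2/\alpha})\qquad(x\ge1).
\end{equation}

Apply Lemma~\ref{lsplit} with $p=1-\PP[\A]$, and transport it to $\D$ by $\psi(\zeta)=(\zeta-4i)/(\zeta+4i)$. Then $\PP[\mathcal S\cap\A]>0$. On $\mathcal S$, the domain $W=\psi(V^0)$ is disjoint from $U$ and contains a fixed disk around $y=\psi(ia)$. The loop around $0$ does not belong to $\Gamma_W$, so $\mathcal S\cap\A$ is determined by $\Gamma\setminus\Gamma_W$.

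Let $\chi\colon\D\to W$ be conformal with $\chi(0)=y$ and $\chi'(0)>0$. Then $\chi'(0)\ge c$. By the Schwarz--Pick lemma, $\chi(U)\subseteq b\D$ for some $b<1$ depending only on $y$. On $\mathcal S\cap\A$, covariance and (\ref{ekoebe}) give
\[
Y\ge\mu(\chi(U))\ge c\,\mu'(U),
\]
where $\mu'$ is the measure of $\chi^{-1}(\Gamma_W)$. Given $\Gamma\setminus\Gamma_W$, this ensemble is a $\CLE_\kappa$ in $\D$. So (\ref{einner}) applies to $\mu'$ and proves the lemma.
\end{proof}

\subsection{Hausdorff measure}\label{sshaus}

We first compare $\Hm^h$ with $\mu$ by means of (\ref{ert}), and then use uniqueness to turn the comparison into an identity.

\begin{proof}[Proof of Theorem~\ref{tmain}]
Let $D=\D$ in the first two steps. By Theorem~\ref{ttail}, $\mu$ is a finite measure.

\emph{Step 1: The upper density is bounded above.} Fix a compact $F\subset\D$ and put $r_k=2^{-k}$. For large $k$, consider the disks $B(z,2r_k)$ with $z\in r_k\mathbb Z^2$ and $\dist(z,F)\le r_k$. Let $H_k$ be the union of those whose mass is at least $\lambda(\log k)^{\alpha/2}(2r_k)^d$. By (\ref{eupper}) and $d+\alpha=2$,
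\[
\E\mu(H_k)\le C_F\,r_k^{-2}\,r_k^{d+\alpha}\exp(-c\lambda^{2/\alpha}\log k)\le C_F\,k^{-2}
\]
for a large $\lambda$ depending only on $\kappa$. So almost surely, $\mu$-almost every $y\in F$ lies in only finitely many $H_k$. Each $B(y,r_k)$ is contained in one of the disks considered. For such $y$ we thus have $\mu(B(y,r_k))\le\lambda(\log k)^{\alpha/2}(2r_k)^d$ for all large $k$. Letting $F$ increase to $\D$, we conclude that
\begin{equation}\label{edensup}
\Theta_\mu\le C\qquad\mu\text{-almost everywhere.}
\end{equation}

\emph{Step 2: The upper density is bounded below.} For compact $F\subset\D$ and small $\delta>0$, let
\[
Z_{F,\delta}=\{y\in\G\cap F:\ \mu(B(y,2r))<c_*h(r)\text{ for all }0<r\le\delta\}.
\]
Suppose that $y\in Z_{F,\delta}$, $z\in\eps\mathbb Z^2$ and $|z-y|<\eps$. Then $B(z,r)\subseteq B(y,2r)$ for $r\ge\eps$, so the event of Proposition~\ref{pheavy} occurs at $z$. Apply that proposition to a compact neighborhood of $F$. It shows that $Z_{F,\delta}$ is covered by $N_\eps$ disks of radius $\eps$, where
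\[
\E[N_\eps]\,h(2\eps)\le C_F\Big(\log\frac1\eps\Big)^{-1/15}\Big(\log\log\frac1\eps\Big)^{\alpha/2}\longrightarrow0.
\]
By Fatou's lemma, $\Hm^h(Z_{F,\delta})=0$ almost surely. Taking a countable union over $F$ and $\delta$ gives
\begin{equation}\label{edenslow}
\Theta_\mu\ge2^{-d}c_*\qquad\Hm^h\text{-almost everywhere on }\G\cap\D.
\end{equation}
By (\ref{ert}), (\ref{edensup}) and (\ref{edenslow}), almost surely
\begin{equation}\label{ecompare}
c\,\mu(A)\le\Hm^h(\G\cap A)\le C\mu(A)\qquad\text{for all Borel }A\subseteq\D.
\end{equation}
Since $d>1$ we have $\Hm^h(\partial\D)=0$, and therefore $0<\Hm^h(\G)<\infty$. By (\ref{ecompare}), the bound (\ref{edenslow}) also holds $\mu$-almost everywhere.

\emph{Step 3: Identification.} In any domain $D$, let $\nu$ be the restriction of $\Hm^h$ to $\G\cap D$. It is a measurable function of $\Gamma$, because the Hausdorff measure of a compact set can be computed from a countable family of finite open covers. We check the conditions of Proposition~\ref{pms}.

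Near a point $y$, a conformal map $\varphi$ multiplies all distances by $|\varphi'(y)|(1+o(1))$. Moreover $h(\lambda r)/h(r)\to\lambda^d$ as $r\downarrow0$, for each $\lambda>0$. Partitioning a Borel set into small pieces therefore gives (i). For (ii), note that $\nu|_V$ is the measure assigned to $\Gamma_V$, while $\G\setminus V$, and hence $\nu|_{D\setminus V}$, is determined by $\Gamma\setminus\Gamma_V$. Condition (iii) follows from (i) and (\ref{ecompare}). Thus $\nu=K\mu$ for a deterministic $K$, and $K>0$ by (\ref{ecompare}). This proves (\ref{emain}).

Finally, consider the measure $\Theta_\mu\,d\mu$. The same scaling property of $h$ gives $\Theta_{\mu_{\varphi(\Gamma)}}(\varphi(y))=\Theta_{\mu_\Gamma}(y)$, so this measure satisfies (i). By the differentiation theorem for Radon measures, for any Borel set $A$ we have $\Theta_\mu=\Theta_{\mu|_A}$ at $\mu$-almost every point of $A$. Taking $A=V$ and $A=D\setminus V$ shows that it inherits (ii) from $\mu$. It satisfies (iii) by (\ref{edensup}). Hence $\Theta_\mu\,d\mu=K'\,d\mu$ for a deterministic $K'$, which is positive by Step~2. This proves (\ref{elil}).
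\end{proof}

\end{document}
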